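\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{Localization of the Wilson--Dirac Operator and Locality of Overlap Fermions for Weakly Coupled $SU(N)$ Lattice Gauge Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hermitian Wilson--Dirac operator in four-dimensional $SU(N)$ lattice gauge theory with the Wilson action, either quenched or with dynamical Wilson or staggered quarks. At negative mass, defects of the gauge field produce eigenvalues inside the gap of the free operator. We prove that at weak coupling the corresponding modes are exponentially localized, uniformly in the volume, up to energies arbitrarily close to the edge of the free spectrum. This establishes the weak-coupling part of the localization picture conjectured by Golterman and Shamir. We deduce that Neuberger's overlap operator is exponentially local, at a rate independent of the coupling, with no admissibility condition on the gauge field. The main tools are reflection positivity and chessboard estimates, which take the place of independence of the disorder, and a topological construction that removes the defects.
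\end{abstract}

\tableofcontents

\section{Introduction}

Neuberger's overlap operator \cite{Neu98} describes massless quarks on a lattice with an exact chiral symmetry \cite{Lu98}. It is given by
\begin{equation}\label{eq:ov}
D_{\rm ov}=1+\gamma_5\sgn(H),
\end{equation}
where $H$ is the Hermitian Wilson--Dirac operator at a mass $-2<m<0$. The sign function couples all lattice sites. The construction defines a local field theory only if these couplings decay exponentially, on a scale proportional to the lattice spacing. Hern\'andez, Jansen and L\"uscher \cite{HJL} proved this for \emph{admissible} gauge fields, in which every plaquette variable is close to the identity; see also \cite{Neu00}. For such fields $H$ has a spectral gap at zero, and the decay follows from the gap.

The gauge fields of lattice QCD are not admissible. Their distribution is proportional to
\begin{equation}\label{eq:intro}
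w(U)\exp\Big(-\beta\sum_p\big(1-\tfrac1N{\rm Re}\tr U_p\big)\Big)\,dU,
\end{equation}
where $w$ is the determinant of the dynamical quarks, and $w=1$ in the quenched theory. Plaquettes far from the identity have positive density at every $\beta$, and forbidding them spoils the positivity of the transfer matrix \cite{Cr}. They also close the gap. There are local configurations carrying exact zero modes of $H$ \cite{BNN}, and simulations find a nonzero density of near-zero modes \cite{EHN}. The problem we address is whether (\ref{eq:ov}) is local for the measure (\ref{eq:intro}).

It was observed in \cite{HJL} that an isolated near-zero mode does no harm. Golterman and Shamir \cite{GS} proposed a picture for a positive density of them. They conjectured that these modes are Anderson localized below a mobility edge, which vanishes only in the Aoki phase \cite{Ao}. At weak coupling that phase should be confined to the vicinity of the masses $m=0,-2,\dots,-8$, and away from it the overlap operator should be local. There is numerical support for this picture \cite{GSS}. To our knowledge, no proof has been given at any finite $\beta$.

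The existing mathematical theory of localization \cite{AM,AW} does not apply, for three reasons. First, the results on random magnetic fields \cite{KNNN,EH} and on correlated potentials \cite{DK} rely on independence or mixing. For (\ref{eq:intro}) at large $\beta$, the decay of correlations is itself a major open problem. Second, $H$ is not monotone in the link variables. Third, at negative mass $H$ is a topological insulator. Cutting a defect out of the lattice therefore creates boundary states in the gap.

In this work we prove localization for all sufficiently large $\beta$, for every $N\ge2$ and every $m\notin\{0,-2,\dots,-8\}$. The localized window can be taken arbitrarily close to the whole gap of the free operator. We then show that $D_{\rm ov}$ is exponentially local, both as a kernel and in its dependence on the gauge field. All constants are independent of the volume, of the masses of the dynamical quarks and of $\beta$. The last uniformity is the one needed in the continuum limit $\beta\to\infty$.

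Our starting point is an idea of Goller and Porta \cite{GP}. They show that Lieb's $\pi$-flux phase \cite{Lieb} survives the coupling to a dynamical $\mathbb Z_2$ gauge field, by combining fermionic reflection positivity with the chessboard estimate \cite{FILS}. This gives a cost for flux defects that is linear in their number, although the fermions are gapless. A competing effect that is only exponential in the number of defects can then be absorbed. See \cite{BGP,FG} for later developments, and \cite{MP} for an early use of chessboard estimates in pure gauge theory.

Here the defects are the large plaquettes, and the competing effect is that they can be resonant. We first \emph{repair} the gauge field near its defects, so that it becomes admissible. The construction proceeds skeleton by skeleton, in the spirit of \cite{Lu82}, and uses $\pi_1(SU(N))=\pi_2(SU(N))=0$. We then expand the resolvent over sets of defects. The only small denominator in each term is a ratio of two determinants, before and after the repair of that set. Both are values of one polynomial in the link variables, so a fractional moment of the ratio is at most exponential in the number of defects. The chessboard estimate beats this growth. Small-value estimates for determinants have been used in non-monotone problems with independent disorder in \cite{Bo,ETV,ESS}. Our passage from resolvents to eigenfunctions follows \cite{ETV}, and the one to the sign function is modelled on \cite{AG}.

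Section \ref{sec:model} contains the definitions and the results, Theorems \ref{thm:main} and \ref{thm:ov}. In Section \ref{sec:RP} we prove reflection positivity and the linear cost of large plaquettes. The repair of the gauge field is carried out in Section \ref{sec:repair}. The two theorems are proved in Sections \ref{sec:proof1} and \ref{sec:proof2}, and an extension lemma is proved in Appendix \ref{app}.

\section{The model}\label{sec:model}

We work on the torus $\Gamma_L=\mathbb Z^4/L\mathbb Z^4$, with $L\in4\mathbb N$. We write $|x-y|$ for the $\ell^\infty$ distance and $\|\cdot\|$ for the operator norm.

\subsection{Pure gauge sector}

Let $N\ge2$. A gauge field assigns a matrix $U_{xy}\in SU(N)$ to each ordered pair of neighbouring sites, with $U_{yx}=U_{xy}^*$. Gauge transformations act by $U^g_{xy}=g(x)U_{xy}g(y)^{-1}$. Let $U_p$ be the ordered product around the plaquette $p$. The Wilson action is
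\begin{equation}\label{eq:S}
S(U)=\beta\sum_p\big(1-\tfrac1N{\rm Re}\tr U_p\big).
\end{equation}
The contribution of $p$ lies between $\frac{\beta}{2N}\|1-U_p\|^2$ and $\frac\beta2\|1-U_p\|^2\le2\beta$.

We will use the \emph{axial gauge} in a box with sides at most $r$, in which the links of a comb-shaped spanning tree equal $1$. Every other link is then a product of at most $3r$ conjugated plaquette variables. In this gauge, therefore,
\begin{equation}\label{eq:axial}
\|1-U_{xy}\|\le 3r\max_p\|1-U_p\|
\end{equation}
throughout the box, the maximum being over the plaquettes of the box.

\subsection{Coupling with fermionic matter}

Let $\gamma_1,\dots,\gamma_4$ be Hermitian Dirac matrices, and set $\gamma_5=\gamma_1\gamma_2\gamma_3\gamma_4$ and $P^\pm_\mu=(1\pm\gamma_\mu)/2$. The Wilson--Dirac operator of mass $m\in\mathbb R$ acts on $\ell^2(\Gamma_L;\mathbb C^4\otimes\mathbb C^N)$ by
\begin{equation}
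(D_m\psi)(x)=(m+4)\psi(x)-\sum_{\mu=1}^4\Big[P_\mu^-U_{x,x+e_\mu}\psi(x+e_\mu)+P_\mu^+U_{x,x-e_\mu}\psi(x-e_\mu)\Big].
\end{equation}
The operator $H=H(U)=\gamma_5D_m$ is self-adjoint, and $\|H\|\le|m|+8$. The staggered operator of mass $m\ge0$ acts on $\ell^2(\Gamma_L;\mathbb C^N)$ by
\begin{equation}
(D^{\rm st}_m\psi)(x)=m\psi(x)+\sum_{\mu=1}^4(-1)^{x_1+\dots+x_{\mu-1}}\Big[U_{x,x+e_\mu}\psi(x+e_\mu)-U_{x,x-e_\mu}\psi(x-e_\mu)\Big].
\end{equation}
Boundary conditions are antiperiodic: for each direction, the hoppings across one hyperplane carry an extra minus sign. This hyperplane can be moved by changing the signs of some $\psi(x)$.

For $U=1$, the symbol of $H^2$ is $(m+\sum_\mu b_\mu)^2+\sum_\mu b_\mu(2-b_\mu)$, with $b_\mu=1-\cos p_\mu$. It is affine in each $b_\mu\in[0,2]$. Hence the free operator on $\mathbb Z^4$ has no spectrum in $(-\Delta(m),\Delta(m))$, where
\begin{equation}
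\Delta(m)=\min_{k=0,\dots,4}|m+2k|.
\end{equation}

The dynamical quarks are described by a weight $w(U)$, which is a product of $n_f\ge0$ determinants. These are pairs $(\det D_{m'})^2$ with arbitrary real masses $m'$, or factors $\det D^{\rm st}_{m'}$ with arbitrary $m'\ge0$. The weight is gauge invariant and nonnegative, and $w(1)>0$ by antiperiodicity. The probability measure of the theory is
\begin{equation}\label{eq:P}
\Prob(dU)=Z^{-1}w(U)e^{-S(U)}\,dU,
\end{equation}
where $dU$ is the product of normalized Haar measures. Expectations are denoted by $\E$.

\subsection{Results}

For an operator $K$, we denote by $K(x,y)$ its $4N\times4N$ block between the sites $x$ and $y$. We write $\one_X$ for the projection on functions supported in $X\subset\Gamma_L$, and $\one_x=\one_{\{x\}}$. Let $\Pi_\lambda$ be the eigenprojection of $H$ for the eigenvalue $\lambda$.

\subsubsection{Localization}

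\begin{theorem}[Localization in the gap]\label{thm:main}
Let $m\notin\{0,-2,-4,-6,-8\}$ and $0<E_0<\Delta(m)$. There are $\beta_0,L_0,C,\gamma>0$ and $s\in(0,1)$, depending only on $N,n_f,m,E_0$, such that the following holds for $\beta\ge\beta_0$, $L\ge L_0$ and all $x,y\in\Gamma_L$. For every $z\notin\mathbb R$ with $|{\rm Re}\,z|\le E_0$,
\begin{equation}\label{eq:FM}
\E\,\big\|(H-z)^{-1}(x,y)\big\|^s\le Ce^{-\gamma|x-y|}.
\end{equation}
Moreover,
\begin{equation}\label{eq:EC}
\E\sum_{\lambda\in\spec H,\ |\lambda|\le E_0}\big\|\Pi_\lambda(x,y)\big\|\le Ce^{-\gamma|x-y|}.
\end{equation}
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item[(i)] The bound (\ref{eq:EC}) gives dynamical localization in infinite volume, for every weak limit of the measures (\ref{eq:P}). Indeed, let $f_1,\dots,f_j$ be continuous, bounded by $1$ and supported in $(-E_0,E_0)$. Then $\max_i\|f_i(H)(x,y)\|$ is a uniform limit of continuous local functions of $U$, so the bound passes to the limit. By monotone convergence it also holds for the supremum over all such $f$. The RAGE theorem \cite{AW} then shows that the spectrum in $(-E_0,E_0)$ is almost surely pure point.
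\item[(ii)] Since $E_0<\Delta(m)$ is arbitrary, the lower limit of the mobility edge as $\beta\to\infty$ is at least the free gap $\Delta(m)$.
\item[(iii)] We prove nothing about extended states, or about the existence of the Aoki phase. The threshold $\beta_0$ is far larger than the values used in simulations.
\end{itemize}
\end{remark}

\subsubsection{Locality of the overlap operator}

For $x\in\Gamma_L$ and $R\in\mathbb N$, let $\mathcal M_{x,R}(U)$ be the set of self-adjoint operators $H'$ such that $\|H'\|\le|m|+8$ and $H'\psi=H\psi$ whenever $\psi$ is supported in $\{u:|u-x|<R\}$. We set $\sgn 0=0$.

\begin{theorem}[Locality without admissibility]\label{thm:ov}
Let $m\notin\{0,-2,-4,-6,-8\}$. There are $\beta_0,L_0,C,\gamma>0$, depending only on $N,n_f,m$, such that for $\beta\ge\beta_0$, $L\ge L_0$ and all $x,R$,
\begin{equation}\label{eq:loc}
\E\sup_{H'\in\mathcal M_{x,R}(U)}\big\|(\sgn H-\sgn H')\one_x\big\|\le Ce^{-\gamma R}.
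\end{equation}
\end{theorem}

\begin{remark}
\leavevmode
\begin{itemize}
\item[(i)] Choose for $H'$ the restriction of $H$ to the ball of radius $R=|x-y|-1$ around $x$, extended by zero. Then $(\sgn H')(y,x)=0$. After a change of $C$, this gives
\begin{equation}
\E\,\|D_{\rm ov}(x,y)\|\le Ce^{-\gamma|x-y|}.
\end{equation}
\item[(ii)] Choose $H'=H(U')$, where $U'$ is \emph{any} field that agrees with $U$ in the ball of radius $R$. This shows that $D_{\rm ov}$ depends quasi-locally on the gauge field. The same is then true of the topological charge density $-\frac12\tr(\sgn H)(x,x)$.
\item[(iii)] The overlap operator is evaluated here in the quenched theory, or in a sea of Wilson or staggered quarks. We do not treat the case in which $w$ is itself an overlap determinant, because we do not know reflection positivity for that weight.
\end{itemize}
\end{remark}

\section{Reflection positivity and chessboard estimates}\label{sec:RP}

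In this section, constants depend only on $N$ and $n_f$ unless stated otherwise.

\subsection{Reflection positivity}

Cut the torus along two opposite hyperplanes that bisect links in a direction $\mu$. Let $\Gamma_\pm$ be the two halves, and let $r$ be the reflection exchanging them. For a field $U$, let $U^+$ be its restriction to the links inside $\Gamma_+$. On the same links, define $U'_{xy}=U_{rx,ry}$. The following fact goes back to \cite{OS,STW}. We give a proof in the form we need.

\begin{lemma}[Reflection positivity]\label{lem:RP}
For bounded, real, gauge-invariant functions $F_1,F_2$ of the links inside $\Gamma_+$,
\begin{equation}
\big(\E\,F_1(U^+)F_2(U')\big)^2\le\E\big[F_1(U^+)F_1(U')\big]\;\E\big[F_2(U^+)F_2(U')\big].
\end{equation}
\end{lemma}

\begin{proof}
By a gauge transformation on the two boundary layers of $\Gamma_-$, we may set all links crossing the cut to $1$. It is then enough to show that $we^{-S}$ is a positive definite kernel in $(U^+,U')$. Products and exponentials of such kernels are positive definite.

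The plaquettes inside the two halves contribute a factor $\phi(U^+)\phi(U')$, with $\phi$ real. A plaquette crossing the cut contributes a constant times $\exp(\frac\beta N{\rm Re}\tr U^+_{xy}U'^*_{xy})$. This is the exponential of a scalar product.

Consider a Wilson determinant. Let $Q_1$ and $Q_2$ project on the last and on the first layer of $\Gamma_+$ in the direction $\mu$. Place the antiperiodic sign on the cut next to the first layer. Let $X$ and $Y$ be the Wilson--Dirac operators restricted to $\Gamma_+$, in the fields $U^+$ and $U'$. Identify $\Gamma_-$ with $\Gamma_+$ by $r$. The reflection exchanges $P_\mu^+$ and $P_\mu^-$, so the block of $\Gamma_-$ equals $\gamma_\mu Y^*\gamma_\mu$. After conjugating that half by $\gamma_\mu$, the full operator becomes
\begin{equation}\label{eq:block}
\begin{pmatrix}X&P\\-P'&Y^*\end{pmatrix},\qquad P=Q_1P_\mu^-+Q_2P_\mu^+,\quad P'=Q_1P_\mu^++Q_2P_\mu^-.
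\end{equation}
The staggered operator has the same form, with $P=P'=Q_1+Q_2$. To see this, change the signs of the $\psi(x)$ so that $\mu$ plays the role of the first direction. The reflection then reverses the signs of all hoppings inside the half.

In both cases $P$ and $P'$ are orthogonal projections. Set $K_X=P'X^{-1}P$. By the Schur complement and Cauchy--Binet formulas, the determinant of (\ref{eq:block}) is
\begin{equation}
\det X\;\overline{\det Y}\;\det(1+K_Y^*K_X)=\sum_j\tr\big[(\det Y\cdot\wedge^jK_Y)^*(\det X\cdot\wedge^jK_X)\big].
\end{equation}
This is a positive definite kernel. The entries of $\det X\cdot\wedge^jK_X$ are polynomials in those of $X$, so the formula extends to singular $X$ and $Y$.
\end{proof}

\subsection{Small values of polynomials}

In the entries of a single link variable and their conjugates, both $w$ and $\det(H-z)$ are polynomials of degree at most $k=8N(n_f+1)$. We set $s_0=1/(4k)$. The next lemma is an inequality of Remez type. We denote by $|F|$ the Haar measure of a set $F$.

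\begin{lemma}\label{lem:poly}
Let $f\not\equiv0$ be a function on $SU(N)^n$ that is a polynomial of degree at most $k$ in each variable. Then, for every measurable $F\subset SU(N)^n$,
\begin{equation}\label{eq:poly}
\int|f|^{-s_0}dU\le C^n(\max|f|)^{-s_0},\qquad\int_F|f|\,dU\ge C^{-n}|F|^{1+4k}\max|f|.
\end{equation}
\end{lemma}

\begin{proof}
Let $f(\theta)$ first be a trigonometric polynomial of degree at most $k$. Then $|f(\theta)|=c\prod_{j=1}^q|e^{i\theta}-\zeta_j|$ with $q\le2k$. For $0<a\le\frac12$ we have $\int_0^{2\pi}|e^{i\theta}-\zeta|^{-a}d\theta\le C(1+|\zeta|)^{-a}$. Since $qs_0\le\frac12$, H\"older's inequality gives
\begin{equation}\label{eq:trig}
\int_0^{2\pi}|f(\theta)|^{-s_0}d\theta\le Cc^{-s_0}\prod_j(1+|\zeta_j|)^{-s_0}\le C|f(0)|^{-s_0}.
\end{equation}

Next, let $n=1$ and fix $U_0\in SU(N)$. Write $U=U_0hth^{-1}$, with $t$ diagonal. By Weyl's integration formula, $dU$ is bounded by a constant times the image of $dh\,dt$. For fixed $h$, the function $f(U_0hth^{-1})$ is a trigonometric polynomial of degree at most $k$ in each of the $N-1$ angles of $t$. Applying (\ref{eq:trig}) to each angle, we get $\int|f|^{-s_0}dU\le C|f(U_0)|^{-s_0}$.

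For general $n$, apply this to one variable after the other, taking as base point a maximum point of $|f|$. This proves the first bound.

By Markov's inequality, the set where $|f|<\tau\max|f|$ has measure at most $C^n\tau^{s_0}$. The choice $\tau=(|F|/2C^n)^{4k}$ gives the second bound.
\end{proof}

\subsection{Chessboard estimates}

\begin{proposition}[Linear cost of large plaquettes]\label{prp:cost}For every $0<\delta<1$ there is $\beta_1(\delta,N,n_f)$ such that, for $\beta\ge\beta_1$ and every set $\mathcal A$ of plaquettes,
\begin{equation}\label{eq:cost}
\Prob\big(\|1-U_p\|>\delta\ \text{ for all }p\in\mathcal A\big)\le\exp\Big(-\frac{\beta\delta^2}{96N}|\mathcal A|\Big).
\end{equation}
\end{proposition}

\begin{proof}
Denote the left side by $q(\mathcal A)$. As in \cite{GP}, we only reflect through links, and so we treat one sublattice of plaquettes at a time. Sort the plaquettes into $24$ families, according to their two directions and to the parities of their position in these directions. Let $\mathcal P$ be one family. It consists of $L^4/4$ disjoint plaquettes, and $q(\mathcal P)>0$. Set $\zeta=q(\mathcal P)^{1/|\mathcal P|}$. We claim that
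\begin{equation}\label{eq:chess}
\Phi(\mathcal A):=q(\mathcal A)\,\zeta^{-|\mathcal A|}\le1\qquad\text{for all }\mathcal A\subset\mathcal P.
\end{equation}

In each direction, the hyperplanes that bisect links but no plaquette of $\mathcal P$ divide the torus into an even number of slabs. Cut along two opposite ones. Let $\mathcal A^\pm$ be the union of $\mathcal A\cap\Gamma_\pm$ and its mirror image. Lemma \ref{lem:RP} and $|\mathcal A^+|+|\mathcal A^-|=2|\mathcal A|$ give
\[
\Phi(\mathcal A)^2\le\Phi(\mathcal A^+)\Phi(\mathcal A^-).
\]
Hence, if $\mathcal A$ maximizes $\Phi$, so do $\mathcal A^\pm$.

Suppose that a maximizer looks the same in $j$ consecutive slabs, where $j$ is at most half the number of slabs. Reflecting at the end of this stretch gives a maximizer that looks the same in $2j$ consecutive slabs. Starting from $j=1$, we reach a maximizer that is the same in all slabs. We repeat this in the other three directions, which preserves the invariances already obtained. The final maximizer is $\emptyset$ or $\mathcal P$, and $\Phi=1$ for both. This proves (\ref{eq:chess}).

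It remains to estimate $\zeta$. Let $F$ be the set of fields with $\|1-U_{xy}\|\le1/\beta$ on all links. For $\beta\ge2$ we have $S\le CL^4$ on $F$, and $|F|\ge\beta^{-CL^4}$. By the second bound in (\ref{eq:poly}),
\[
Z\ge\beta^{-CL^4}\max w.
\]
On the event defining $q(\mathcal P)$ we have $S\ge\beta\delta^2|\mathcal P|/(2N)$. Therefore $\zeta\le\beta^Ce^{-\beta\delta^2/(2N)}$, which is at most $e^{-\beta\delta^2/(4N)}$ for large $\beta$. Finally, any set of plaquettes has at least $1/24$ of its elements in one family.
\end{proof}

\section{Repairing the gauge field}\label{sec:repair}

Let $\ell$ be a large integer and let $L\ge8\ell$. Divide each coordinate circle into intervals with lengths between $\ell$ and $2\ell$. The products of four closed intervals are called \emph{cells}. Their faces of dimension $j=0,\dots,4$ are boxes of the original lattice. The union of the faces of dimension at most $j$ is the \emph{$j$-skeleton}.

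A cell is \emph{bad} if it contains a plaquette with $\|1-U_p\|>\ell^{-2}$, and \emph{good} otherwise. Let $\cB$ be the set of bad cells. A face is good if it lies in a good cell. A link is \emph{free} if it lies in no good cell.

\subsection{The repaired field}

We use the following quantitative form of $\pi_0=\pi_1=\pi_2=0$ for $SU(N)$. It is proved in Appendix \ref{app}.

\begin{lemma}[Lipschitz extension]\label{lem:ext}
For every $b>0$ there are $b'$ and $\ell_0$, depending only on $b$ and $N$, with the following property. Let $\ell\ge\ell_0$, and let $\sigma$ be a face of dimension $1$, $2$ or $3$. Let $\phi$ map the sites of $\partial\sigma$ to $SU(N)$, with $\|\phi(x)-\phi(y)\|\le b/\ell$ on every link of $\partial\sigma$. Then $\phi$ extends to $\sigma$, with $\|\phi(x)-\phi(y)\|\le b'/\ell$ on every link of $\sigma$.
\end{lemma}

\begin{proposition}[Removing the defects]\label{prp:repair}
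There is $a=a(N)$ such that the following holds for all large $\ell$. For every gauge field $U$ there is a gauge field $\bar U$ that agrees with $U$ on all links that are not free, and satisfies
\begin{equation}\label{eq:adm}
\|1-\bar U_p\|\le a\,\ell^{-2}\qquad\text{for every plaquette }p.
\end{equation}
\end{proposition}

\begin{proof}
We construct $\bar U$ on the $j$-skeleton by induction on $j$, keeping $\bar U=U$ on the good faces. For $j\le3$ we also construct a gauge transformation $g$ on the $j$-skeleton. The inductive hypothesis is that, on the $j$-skeleton,
\begin{equation}\label{eq:ind}
\|1-\bar U^g_{xy}\|\le a_j/\ell,\qquad\|1-\bar U_p\|\le a_j/\ell^2,
\end{equation}
with $a_j$ depending only on $N$. For $j=4$ only the second bound is claimed. For $j=0$ we take $g=1$. Now let $\sigma$ be a face of dimension $j\ge1$, and assume (\ref{eq:ind}) on $\partial\sigma$.

\emph{Good faces.} The second bound holds by the definition of a good cell, so for $j=4$ there is nothing to do. Let $j\le3$, and let $h$ be the transformation to the axial gauge on $\sigma$. By (\ref{eq:axial}), $\|1-U^h_{xy}\|\le6/\ell$ on $\sigma$. On $\partial\sigma$, set $\phi=gh^{-1}$. Since $U^g_{xy}=\phi(x)U^h_{xy}\phi(y)^{-1}$, we have
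\[
\|\phi(x)-\phi(y)\|\le(a_{j-1}+6)/\ell
\]
on the links of $\partial\sigma$. Extend $\phi$ by Lemma \ref{lem:ext}, and define $g=\phi h$ on $\sigma$. Then (\ref{eq:ind}) holds on $\sigma$.

\emph{Other faces.} On $\partial\sigma$, write $\bar U^g_{x,x+e_\nu}=e^{A_\nu(x)}$, with $A_\nu(x)\in\mathfrak{su}(N)$ and $\|A_\nu(x)\|\le C/\ell$. Let $dA$ denote the lattice curl. Whenever $A=O(\ell^{-1})$, the plaquette variables of $e^A$ equal $1+dA+O(\ell^{-2})$. Hence $\|dA\|\le C/\ell^2$ on $\partial\sigma$. We now extend $A$ to $\sigma$, preserving both bounds.

Use coordinates $0\le x_\mu\le\ell_\mu$ on $\sigma$, and provisionally set $A=0$ on the interior links. For each direction $\mu$ of $\sigma$, define $(I_\mu A)_\mu=0$. For $\nu\ne\mu$, define $I_\mu$ by linear interpolation between the two faces orthogonal to $e_\mu$:
\[
(I_\mu A)_\nu(x)=\Big(1-\frac{x_\mu}{\ell_\mu}\Big)A_\nu(x)\big|_{x_\mu=0}+\frac{x_\mu}{\ell_\mu}A_\nu(x)\big|_{x_\mu=\ell_\mu}.
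\]
The operators $I_\mu$ commute. With $I_T=\prod_{\mu\in T}I_\mu$, set
\begin{equation}
\tilde A=A-\prod_\mu(1-I_\mu)A=\sum_{T\ne\emptyset}(-1)^{|T|+1}I_TA.
\end{equation}
The range of $1-I_\mu$ vanishes on the links lying in the faces $x_\mu\in\{0,\ell_\mu\}$. So $\tilde A=A$ on $\partial\sigma$. Clearly $\|\tilde A\|\le C/\ell$.

Consider $d(I_TA)$ on a plaquette with directions $\nu,\rho$.
\begin{itemize}
\item If $\nu,\rho\notin T$, it is a convex combination of values of $dA$ on $\partial\sigma$.
\item If $\nu\in T$ and $\rho\notin T$, then $(I_TA)_\nu=0$, and $(I_TA)_\rho$ is affine in $x_\nu$ with slope $O(\ell^{-2})$.
\item If $\nu,\rho\in T$, it vanishes.
\end{itemize}
Thus $\|d\tilde A\|\le C/\ell^2$ on $\sigma$. Set $g=1$ on the interior sites of $\sigma$, and define $\bar U$ by $\bar U^g=e^{\tilde A}$. Then (\ref{eq:ind}) holds on $\sigma$, and the induction is complete.
\end{proof}

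Let $\cG$ be the $\sigma$-algebra generated by $\cB$ and by the variables on the links that are not free. For each value of $\cB$, the conditions on $\bar U$ in Proposition \ref{prp:repair} are closed and involve only those variables. By the measurable selection theorem, we may therefore choose $\bar U$ to be $\cG$-measurable. We set $\bar H=H(\bar U)$.

\subsection{The gap of the repaired operator}

The next statement is a variant of the bounds of \cite{HJL,Neu00}, valid for every mass.

\begin{proposition}\label{prp:gap}
For all $\psi$, we have $\|\bar H\psi\|\ge(\Delta(m)-C/\ell)\|\psi\|$, with $C=C(N)$.
\end{proposition}

\begin{proof}
For each $0$-dimensional face $v$, let $B_v$ be the union of the $16$ cells containing it. Taking products of cosine profiles, choose functions $\chi_v$ that vanish outside the interior of $B_v$, have increments at most $C/\ell$ along links, and satisfy $\sum_v\chi_v^2=1$.

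By (\ref{eq:axial}) and (\ref{eq:adm}), there is a gauge on $B_v$ in which all links of $\bar U$ are within $C/\ell$ of $1$. Comparing with the free operator on $\mathbb Z^4$ gives
\[
\|\bar H\chi_v\psi\|\ge(\Delta(m)-C/\ell)\|\chi_v\psi\|.
\]
Moreover, $\sum_v\|[\bar H,\chi_v]\psi\|^2\le C\ell^{-2}\|\psi\|^2$. Since $\|\bar H\psi\|^2=\sum_v\|\chi_v\bar H\psi\|^2$, the claim follows from Minkowski's inequality.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

Fix $E_0<E_1<E_2<\Delta(m)$. Then fix $\ell$ so large that Proposition \ref{prp:repair} applies and $\bar H$ has no spectrum in $(-E_2,E_2)$. From now on, constants may depend on $N,n_f,m,E_0$, and hence on $\ell$. They never depend on $\beta$ or $L$.

The Combes--Thomas estimate \cite[Chapter 10]{AW} states that the resolvent of a bounded self-adjoint nearest-neighbour operator decays exponentially. Its constants depend only on the norm of the operator and on a lower bound for the distance to the spectrum. Thus $\bar G=(\bar H-z)^{-1}$ satisfies
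\begin{equation}\label{eq:CT}
\|\bar G(x,y)\|\le Ce^{-2\gamma_1|x-y|}\qquad\text{for }|{\rm Re}\,z|\le E_1,
\end{equation}
for some $\gamma_1>0$.

A cell contains at most $6(2\ell+1)^4$ plaquettes, and a plaquette lies in at most $4$ cells. Apply Proposition \ref{prp:cost} with $\delta=\ell^{-2}$, and take a union bound over the choice of one large plaquette in each cell. We obtain $c_1>0$ such that, for large $\beta$ and every set $A$ of cells,
\begin{equation}\label{eq:Peierls}
\Prob(A\subset\cB)\le e^{-c_1\beta|A|}.
\end{equation}

Assign each link, once and for all, to one of the cells containing it. Let $V_c$ be the part of $H-\bar H$ coming from the links assigned to the cell $c$. It involves only free links, and it vanishes if $c$ is good. For a set $\Lambda$ of cells, define
\begin{equation}
H_\Lambda=\bar H+\sum_{c\in\Lambda\cap\cB}V_c,\qquad G_\Lambda(z)=(H_\Lambda-z)^{-1}.
\end{equation}
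This is the Wilson--Dirac operator of the field that has been repaired outside $\Lambda$. If $\Lambda$ consists of all cells, then $H_\Lambda=H$.

Two cells \emph{touch} if they share a site. We call a random number $z$ \emph{external to $\Lambda$} if $z\notin\mathbb R$, $|{\rm Re}\,z|\le E_1$, and $z$ depends only on $\cG$ and on the free links assigned to cells that touch no cell of $\Lambda$. In particular, constants in this strip are external to every $\Lambda$.

\subsection{Ratios of determinants}

For $A\subset\Lambda$, let
\begin{equation}
\rho_A=\Big|\frac{\det(H_{\Lambda\setminus A}-z)}{\det(H_\Lambda-z)}\Big|.
\end{equation}

\begin{lemma}\label{lem:ratio}
Let $z$ be external to $\Lambda$, and let $\beta\ge1$ and $0<s\le s_0$. There is $C_1$ such that, on the event $A\subset\cB$,
\begin{equation}
\E\big[\rho_A^s\,\big|\,\cG\big]\le e^{C_1s\beta|A|}.
\end{equation}
\end{lemma}

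\begin{proof}
In each cell $c$, fix a link $e_c$ near its centre. It lies in no other cell, so it is free when $c$ is bad. Let $\mathcal E$ consist of the free links assigned to the cells of $A$, together with the links $e_c$ for all bad cells $c$ touching a cell of $A$. Then $n=|\mathcal E|\le C|A|$.

Condition on $\cG$ and on all links outside $\mathcal E$. This fixes $\bar U$ and $z$. The conditional law of the links in $\mathcal E$ has density proportional to $\one_Fwe^{-S}$. Here $F$ is the event that every cell of $\cB$ containing a link of $\mathcal E$ is bad. There is no further constraint, because good cells contain no free links.

Each cell that appears in the definition of $F$ has its link $e_c$ in $\mathcal E$. Under the Haar measure, given the other links, a plaquette through $e_c$ is Haar distributed, independently for different $c$. For large $\ell$, it makes $c$ bad with probability at least $\frac12$. Hence $|F|\ge2^{-n}$.

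Each link lies in six plaquettes, so $S$ varies by at most $12\beta n$ as a function of the links in $\mathcal E$. The second bound in (\ref{eq:poly}), applied to $w$, now shows that the conditional density with respect to the Haar measure is at most $C^ne^{12\beta n}$.

Let $f=\det(H_\Lambda-z)$, viewed as a polynomial in the links of $\mathcal E$. The numerator of $\rho_A$ is also a value of $f$: it is obtained by replacing $U$ with $\bar U$ on the free links assigned to $A$. Thus $\rho_A\le\max|f|/|f|$. By the first bound in (\ref{eq:poly}), the conditional expectation of $\rho_A^{s_0}$ is at most $C^ne^{12\beta n}$. Jensen's inequality gives the claim for $s\le s_0$.
\end{proof}

We now fix $s=\min\{s_0,\,c_1/(2C_1)\}$. Combining Lemma \ref{lem:ratio} with (\ref{eq:Peierls}), we get
\begin{equation}\label{eq:beat}
\E\big[\one_{\{A\subset\cB\}}\,\rho_A^s\big]\le e^{-c_1\beta|A|/2}.
\end{equation}
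This is the step where the linear cost of the defects overcomes their resonances.

\subsection{Expansion over sets of defects}

We identify a cell with one of its corners when measuring distances. For a set $A$ of cells, let $\mathcal L(A)$ be the minimal length of a tree with vertex set $A$.

\begin{proposition}\label{prp:FM}
There are $\beta_0,C,\gamma>0$ such that, for $\beta\ge\beta_0$, every $\Lambda$ and every $z$ external to $\Lambda$,
\begin{equation}\label{eq:FML}
\E\,\|G_\Lambda(z)(x,y)\|^s\le Ce^{-\gamma|x-y|}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal K_c$ be the space of spinor fields on the sites of the cell $c$. Its dimension is bounded by a constant. Let $\mathcal K=\bigoplus_{c\in\Lambda\cap\cB}\mathcal K_c$, and let $\iota$ map a field on $\Gamma_L$ to the collection of its restrictions. Then $H_\Lambda-\bar H=\iota^*v\iota$, where $v$ is bounded and block diagonal with respect to the cells.

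Define the matrix $M=1+v\iota\bar G\iota^*$ on $\mathcal K$. The resolvent identity and Sylvester's determinant identity give
\begin{equation}\label{eq:Krein}
G_\Lambda=\bar G-\bar G\iota^*M^{-1}v\iota\bar G,\qquad\det(H_{\Lambda\setminus A}-z)=\det(\bar H-z)\,\det M^{(A)}.
\end{equation}
Here $M^{(A)}$ is obtained from $M$ by deleting the rows and columns of the cells in $A$. Let $c(i)$ be the cell of the matrix index $i$. By (\ref{eq:CT}),
\begin{equation}\label{eq:row}
\sum_{i'}|M_{ii'}|\,e^{\gamma_1|c(i)-c(i')|}\le C\qquad\text{for every }i.
\end{equation}

Cramer's rule reads
\begin{equation}
(M^{-1})_{ij}\det M=\sum_{\pi:\,\pi(j)=i}\sgn(\pi)\prod_{l\ne j}M_{l,\pi(l)}.
\end{equation}
For each permutation $\pi$, draw an edge between the cells $c(l)$ and $c(\pi(l))$, for all $l\ne j$. Let $A$ be the connected component of $c(i)$. It contains $c(j)$, because the orbit $i,\pi(i),\pi^2(i),\dots$ reaches $j$. Hence $\pi$ permutes the indices of $A$ among themselves. For fixed $A$, its action on the remaining indices is unconstrained, and summing over that action gives $\det M^{(A)}$.

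The edges inside $A$ contain a spanning tree, so their total length is at least $\mathcal L(A)$. Extract the factor $e^{-\gamma_1\mathcal L(A)}$, and then sum over each $\pi(l)$ independently, using (\ref{eq:row}). There are at most $C|A|$ indices $l$. By (\ref{eq:Krein}), we obtain
\begin{equation}\label{eq:expansion}
|(M^{-1})_{ij}|\le\sum_{\substack{A\subset\Lambda\cap\cB\\A\ni c(i),c(j)}}C^{|A|}e^{-\gamma_1\mathcal L(A)}\rho_A.
\end{equation}

Insert (\ref{eq:expansion}) and (\ref{eq:CT}) in (\ref{eq:Krein}), use $(\sum_ia_i)^s\le\sum_ia_i^s$, and apply (\ref{eq:beat}). With $\alpha=s\gamma_1$ and $\varepsilon=Ce^{-c_1\beta/2}$, this gives
\begin{equation}\label{eq:sumA}
\E\,\|G_\Lambda(x,y)\|^s\le Ce^{-\alpha|x-y|}+C\sum_{c,c'}e^{-\alpha|x-c|-\alpha|c'-y|}\sum_{A\ni c,c'}\varepsilon^{|A|}e^{-\alpha\mathcal L(A)}.
\end{equation}

If $c,c'\in A$, then $\mathcal L(A)\ge|c-c'|$. Set $\Sigma=\sum_{u\in\mathbb Z^4}e^{-\alpha|u|/2}$. Cayley's formula for the number of trees gives
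\[
\sum_{A\ni c,\ |A|=n}e^{-\alpha\mathcal L(A)/2}\le\frac{n^{n-2}}{(n-1)!}\,\Sigma^{n-1}\le(e\Sigma)^n.
\]
Choose $\beta_0$ so large that $\varepsilon e\Sigma\le\frac12$. The sum over $A$ in (\ref{eq:sumA}) is then at most $e^{-\alpha|c-c'|/2}$. Summing over $c$ and $c'$ yields (\ref{eq:FML}), with $\gamma=\alpha/2$.
\end{proof}

Taking for $\Lambda$ the set of all cells proves (\ref{eq:FM}).

\subsection{Eigenfunctions}

We turn to (\ref{eq:EC}). By the Cauchy--Schwarz inequality, the sum in (\ref{eq:EC}) never exceeds $4N$. We may therefore assume that $R=\lfloor|x-y|/4\rfloor$ is large. Set $\eta=e^{-\gamma R/5}$, with $\gamma$ as in (\ref{eq:FML}).

For $u\in\{x,y\}$, let $\Lambda_u$ be the set of cells that meet the ball of radius $R+1$ around $u$. No cell of $\Lambda_x$ touches a cell of $\Lambda_y$. Abbreviate $H_u=H_{\Lambda_u}$ and $G_u=G_{\Lambda_u}$. Let $\partial_u$ be the set of sites at distance $R$ or $R+1$ from $u$, and set
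\[
t_u(z)=\|\one_uG_u(z)\one_{\partial_u}\|.
\]
Let $\chi$ be the indicator function of the ball of radius $R$ around $u$. If $H\psi=\lambda\psi$, then $(H_u-\lambda)\chi\psi=[H,\chi]\psi$. Hence, if $\lambda\notin\spec H_u$,
\begin{equation}\label{eq:Poisson}
\|\psi(u)\|\le C\,t_u(\lambda)\,\|\one_{\partial_u}\psi\|.
\end{equation}
We exclude two unlikely events.

\emph{Slow decay at a grid point.} Take an $\eta^3$-net $\{\lambda_i\}$ of $[-E_0,E_0]$ with at most $C\eta^{-3}$ points, and set $z_i=\lambda_i+i\eta^3$. By (\ref{eq:FML}), $\E\,t_u(z_i)^s\le CR^3\eta^5$. So, outside an event of probability $CR^3\eta$, we have $t_u(z_i)\le\eta$ for all $i$ and for both values of $u$.

Let $|\lambda|\le E_0$ and $\dist(\lambda,\spec H_u)\ge\eta$. For the nearest $z_i$, the resolvent identity gives $\|G_u(\lambda)-G_u(z_i)\|\le4\eta$. Outside the exceptional event we thus have
\begin{equation}\label{eq:nonres}
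t_u(\lambda)\le5\eta\qquad\text{whenever }|\lambda|\le E_0\text{ and }\dist(\lambda,\spec H_u)\ge\eta.
\end{equation}

\emph{A common resonance.} Suppose that some $\lambda\in[-E_0,E_0]$ is within $\eta$ of both $\spec H_x$ and $\spec H_y$. Then $H_x$ has an eigenvalue $\lambda'\in[-E_1,E_1]$ with
\[
\|G_y(\lambda'+i\eta)\|\ge1/(3\eta).
\]
The operator $H_x-\bar H$ has rank at most $CR^4$. So $H_x$ has at most $CR^4$ eigenvalues in $[-E_1,E_1]$. List them in increasing order, completing the list with zeros. Each entry $\lambda'$ depends only on $\cG$ and on the free links assigned to $\Lambda_x$. Hence $\lambda'+i\eta$ is external to $\Lambda_y$.

With $V=H_y-\bar H$, we have $G_y=\bar G-\bar GV\bar G+\bar GVG_yV\bar G$, and $V$ is supported on at most $CR^4$ sites. By (\ref{eq:FML}), $\E\|G_y(\lambda'+i\eta)\|^s\le CR^4$. Therefore a common resonance has probability at most $CR^8\eta^s$.

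Outside these two events, every eigenvalue $\lambda\in[-E_0,E_0]$ of $H$ is at distance at least $\eta$ from $\spec H_x$ or from $\spec H_y$. Let $\{\psi\}$ be an orthonormal eigenbasis of $H$. By (\ref{eq:Poisson}) and (\ref{eq:nonres}), the eigenvalues of the first kind contribute at most
\[
C\eta\sum_\psi\|\one_{\partial_x}\psi\|\,\|\psi(y)\|\le C\eta\,(4N|\partial_x|)^{1/2}(4N)^{1/2}\le CR^{3/2}\eta
\]
to the sum in (\ref{eq:EC}). The same bound holds for those of the second kind. Altogether, the left side of (\ref{eq:EC}) is at most $CR^8\eta^s$. This proves (\ref{eq:EC}) with a smaller $\gamma$, and completes the proof of Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:ov}}\label{sec:proof2}

We apply Theorem \ref{thm:main} with $E_0=\Delta(m)/2$. Let $H'\in\mathcal M_{x,R}(U)$. For real $\eta\ne0$, let $G(\eta)=(H-i\eta)^{-1}$ and $G'(\eta)=(H'-i\eta)^{-1}$. Let $O=\{u:|u-x|\ge R\}$, and set
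\[
t(\eta)=\|\one_OG(\eta)\one_x\|.
\]
This quantity does not depend on $H'$. Since $H'-H=(H'-H)\one_O$, the resolvent identity gives
\begin{equation}\label{eq:diff}
\big\|(G'(\eta)-G(\eta))\one_x\big\|\le C\,t(\eta)/|\eta|.
\end{equation}

Set $\eta_0=e^{-\gamma R/2}$. Combining $\|G(\eta)\|\le1/|\eta|$ with (\ref{eq:FM}), we get
\begin{equation}\label{eq:mom}
\E\,t(\eta)\le|\eta|^{s-1}\,\E\,t(\eta)^s\le C|\eta|^{s-1}\eta_0,\qquad\E\,\|\eta_0G(\eta_0)\one_x\|\le C\eta_0^s.
\end{equation}

We split the sign function as
\begin{equation}
\sgn\lambda=\varphi(\lambda)+\frac1\pi\int_{\eta_0}^\infty\Big(\frac1{\lambda-i\eta}+\frac1{\lambda+i\eta}\Big)d\eta,\qquad\varphi(\lambda)=\frac2\pi\int_0^{\eta_0}\frac{\lambda\,d\eta}{\lambda^2+\eta^2}.
\end{equation}
Since $\frac2\pi\theta\le\sin\theta$ on $[0,\pi/2]$, we have $|\varphi(\lambda)|\le\eta_0/|\lambda-i\eta_0|$. The spectral theorem and (\ref{eq:diff}) then give
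\[
\|\varphi(H)\one_x\|+\|\varphi(H')\one_x\|\le2\|\eta_0G(\eta_0)\one_x\|+Ct(\eta_0).
\]
Using (\ref{eq:diff}) also for the integral, we find
\begin{equation}
\big\|(\sgn H-\sgn H')\one_x\big\|\le2\|\eta_0G(\eta_0)\one_x\|+Ct(\eta_0)+C\int_{|\eta|\ge\eta_0}\frac{t(\eta)}{|\eta|}\,d\eta.
\end{equation}
The right side is independent of $H'$. By (\ref{eq:mom}), its expectation is at most $C\eta_0^s=Ce^{-s\gamma R/2}$. This proves Theorem \ref{thm:ov}. \qed

\appendix

\section{Proof of Lemma \ref{lem:ext}}\label{app}

If $\sigma$ has dimension $1$, we join the two values of $\phi$ by a geodesic.

Let the dimension be $j=2$ or $3$. Interpolate $\phi$ multilinearly, as a matrix-valued function, on the elementary links and squares of $\partial\sigma$. The result stays within $Cb/\ell$ of $SU(N)$. For large $\ell$ we can therefore compose it with the nearest-point projection on the group. After rescaling $\sigma$ to the unit cube $Q$, we obtain a map $\phi:\partial Q\to SU(N)$ with Lipschitz constant at most $Cb$.

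By the Arzel\`a--Ascoli theorem, these maps form a relatively compact set in the uniform norm. Since $\pi_{j-1}(SU(N))=0$, each of them extends continuously to $Q$, and the extension can be approximated uniformly by smooth maps into the group. Hence there are finitely many smooth maps $\Phi_1,\dots,\Phi_J:Q\to SU(N)$, depending only on $b$ and $N$, such that each $\phi$ is within $1/N$ of some $\Phi_i$ on $\partial Q$.

For this $i$, the map $X=\log(\Phi_i^{-1}\phi)$ takes values in $\mathfrak{su}(N)$. Its supremum and its Lipschitz constant are bounded in terms of $b$ and $N$. Extend each component of $X$ to $Q$ by McShane's theorem. Then $\Phi_ie^X$ extends $\phi$, and its Lipschitz constant is bounded in terms of $b$ and $N$. Its restriction to the lattice sites is the required extension. \qed

\end{document}
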